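\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Ground states of long-range Ising models]{A Bernstein theorem for the ground states of long-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ground states of the ferromagnetic Ising model on $\Z^3$ with couplings $|x-y|^{-3-s}$, for every $s\in(0,1)$. They are exactly the lexicographic half-spaces. In particular, every interface is a plane.

We also treat periodic couplings in any dimension, and show that a ground state which is flat along one sequence of large scales lies at bounded distance from a hyperplane. The flatness assumption is automatic for $d\le3$, and for $d\le7$ when $s$ is close to $1$.
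\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the shape of interfaces in a ferromagnet at zero temperature. A spin configuration on $\Z^d$ is a ground state if its energy cannot be lowered by flipping finitely many spins. For nearest neighbor interactions there are very many ground states: an orthant is one, and so is every monotone staircase. For long-range interactions, ground states with a flat interface are known to exist in every direction. The question that we address is whether there are any others. It is the lattice form of the Bernstein problem for minimal surfaces and, to our knowledge, it has been open in every dimension $d\ge3$.

We give two answers, both for couplings which decay like $|x-y|^{-d-s}$ with $s\in(0,1)$. The first is a complete list of the ground states of the translation invariant model in three dimensions. The second is a rigidity theorem in arbitrary dimension, which also covers periodic media.
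\medskip

Let us describe the model. We fix $d\ge2$, $s\in(0,1)$ and an integer $\tau\ge1$. The coupling $J:\Z^d\times\Z^d\to[0,\infty)$ is symmetric, vanishes on the diagonal and satisfies, for some $\lambda>0$,
\begin{gather}
J(x+k,y+k)=J(x,y)\qquad\text{for }k\in\tau\Z^d,\label{J1}\\
\lambda|x-y|^{-d-s}\le J(x,y)\le\lambda^{-1}|x-y|^{-d-s}\qquad\text{for }x\ne y.\label{J2}
\end{gather}
Here $|\cdot|$ is the Euclidean norm. We also assume that there is a positive function $a(x,y)$, which is $\tau\Z^d$-periodic in each variable, such that
\begin{equation}\label{J3}
\sum_{y\ne x}|x-y|\,\Big|J(x,y)-\frac{a(x,y)}{|x-y|^{d+s}}\Big|<\infty\qquad\text{for every }x\in\Z^d.
\end{equation}
The main example is $J(x,y)=|x-y|^{-d-s}$, with $\tau=1$. One may add to it a ferromagnetic finite range interaction of any strength.

We identify a configuration with the set $E\subset\Z^d$ of its positive spins. If $f:\Z^d\to\R$ differs from $\chi_E$ at finitely many sites, its relative energy is the absolutely convergent sum
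\[
\mathcal H(f\,|\,E):=\sum_{x,y\in\Z^d}J(x,y)\Big(|f(x)-f(y)|-|\chi_E(x)-\chi_E(y)|\Big).
\]
We call $E$ a \emph{ground state} if $\mathcal H(\chi_F\,|\,E)\ge0$ whenever $F\triangle E$ is finite. It is \emph{nonconstant} if $E\ne\emptyset$ and $E\neq\Z^d$.

The construction of minimizers that stay close to a plane goes back to Morse \cite{Mo} and Hedlund \cite{He} for geodesics, and was developed in higher dimensions in \cite{Mos,Ba,CL1}. Planelike ground states were found by Caffarelli and de la Llave \cite{CL2} for periodic Ising models of finite range, and by Cozzi, Dipierro and Valdinoci \cite{CDV} for long-range ones. The latter paper also connects the long-range model with nonlocal minimal surfaces. Recently, Dipierro, Sabbatini and Valdinoci \cite{DSaV} proved by a discrete calibration that the half-space configuration is a ground state. For interfaces at positive temperature in two dimensions, see \cite{CELR}.

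Our first result is a converse to these constructions. We call $E\subset\Z^d$ a \emph{lexicographic half-space} if there are affine functions $\ell_1,\dots,\ell_k$ such that
\[
x\in E\iff(\ell_1(x),\dots,\ell_k(x))\text{ is nonzero and its first nonzero entry is negative.}
\]
Constant functions are allowed. The functions $\ell_2,\dots,\ell_k$ serve only to decide the spins on $\{\ell_1=0\}$.

\begin{theorem}\label{thm_class}
Let $d\le3$, $s\in(0,1)$, and let $J$ satisfy \eqref{J1}--\eqref{J3} with $\tau=1$. Then $E\subset\Z^d$ is a ground state if and only if it is a lexicographic half-space.
\end{theorem}

Thus, in three dimensions, an interface is a plane with at most one straight step, and the step has at most one kink.
\medskip

To state the second result, we associate with $E$ the set
\[
\E:=E+[-\tfrac12,\tfrac12)^d\subset\R^d.
\]
We say that $E$ is \emph{asymptotically flat} if, for some sequence $r_j\to\infty$, the sets $r_j^{-1}\E$ converge in $L^1_{\rm loc}(\R^d)$ to a half-space whose boundary contains the origin.

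\begin{theorem}\label{thm_flat}
Let $d\ge2$, $s\in(0,1)$, and let $J$ satisfy \eqref{J1}--\eqref{J3}. There is $M\ge0$, depending only on $d$, $s$, $\tau$ and $J$, with the following property. If $E$ is an asymptotically flat ground state, then there is a unit vector $\omega$ such that
\begin{equation}\label{birkhoff}
E-z\subset E\qquad\text{for all }z\in\tau\Z^d\text{ with }z\cdot\omega>0,
\end{equation}
and there is $t\in\R$ such that
\begin{equation}\label{planelike}
\{x\in\Z^d:\ x\cdot\omega<t\}\subset E\subset\{x\in\Z^d:\ x\cdot\omega\le t+M\}.
\end{equation}
If $\tau=1$, one can take $M=0$.
\end{theorem}

In low dimensions, asymptotic flatness follows from known classification theorems for nonlocal minimal cones, which we recall in Section \ref{sec_frac}.

\begin{corollary}\label{cor_dim}
The conclusions of Theorem \ref{thm_flat} hold for every nonconstant ground state $E$ in each of the following cases:
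\begin{itemize}
\item[(i)] $d\le3$;
\item[(ii)] $d\le7$ and $s\in(s_*,1)$, where $s_*<1$ is an absolute constant;
\item[(iii)] $E-z\subset E$ for some $z\in\Z^d\setminus\{0\}$, and either $d=4$, or $d\le8$ and $s\in(s_*,1)$.
\end{itemize}
\end{corollary}

For $s\le s_*$, the cases $d=3$ in (i) and $d=4$ in (iii), and hence Theorem \ref{thm_class} for $d=3$, use a recent theorem of Thompson \cite{Th}. Theorem \ref{thm_flat} does not depend on it. Nonflat minimizing cones exist for $d\ge8$ \cite{dPW}, and for $d=7$ and small $s$ \cite{Pal}. We do not know whether they give rise to nonflat ground states, and we do not treat the range $s\ge1$.
\medskip

The closest earlier result is due to Dipierro, Serra and Valdinoci \cite{DSV}, who proved that asymptotically flat solutions of the fractional Allen--Cahn equation are one-dimensional. On a lattice one cannot slide by small amounts, and short-range bonds produce a crystalline energy which competes with the nonlocal one when the interface is very flat. We therefore do not linearize around a plane.

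Instead, we write the lattice energy as the fractional perimeter plus a remainder. A splitting of this type is used in \cite{MV} for a Dirichlet to Neumann energy. Here the point is that the relative size of the remainder at scale $r$ is a negative \emph{power} of $r$. A penalization in the spirit of \cite{CiL} then produces a regular surface which approximates the interface with a power rate. This rate forces the approximate normals to converge, with a limit independent of the base point. The passage from large-scale regularity to a Liouville theorem is familiar in homogenization \cite{AL}. Finally, we return to the lattice scale by comparing $E$ with one of its translates. As in \cite{SV}, the gain comes from the interaction between the two parts of the symmetric difference.

\subsection*{Structure of the paper}
Section \ref{sec_size} contains the density estimates and a bound on the size of the interface. In Section \ref{sec_frac} we show that ground states almost minimize the fractional perimeter. Section \ref{sec_decay} gives the decay of the flatness. In Section \ref{sec_rigid} we prove Theorem \ref{thm_flat} and Corollary \ref{cor_dim}, and in Section \ref{sec_class} we prove Theorem \ref{thm_class}. The appendix deals with the spins on a single lattice plane.

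Unless otherwise stated, $c$ and $C$ denote positive constants which depend only on $d$, $s$, $\tau$ and $J$.

\section{Density estimates and size of the interface}\label{sec_size}

For $A,B\subset\Z^d$ we set $L(A,B):=\sum_{x\in A,\,y\in B}J(x,y)$, and we write $Q_m(x):=\{y\in\Z^d:|y-x|_\infty\le m\}$. Let $E$ be a ground state. Then $E^c$ is a ground state too, and comparison with $E\setminus A$ gives
\begin{equation}\label{remove}
L(A,E^c)\le L(A,E\setminus A)\qquad\text{for every finite }A\subset E.
\end{equation}
Moreover, since $|f(x)-f(y)|\ge\int_0^1|\chi_{\{f>t\}}(x)-\chi_{\{f>t\}}(y)|\,dt$, we have
\begin{equation}\label{real}
\mathcal H(f\,|\,E)\ge0\qquad\text{for every real }f\text{ with }f-\chi_E\text{ finitely supported}.
\end{equation}

The next estimates are the lattice version of those in \cite{CRS}; see also \cite{CDV}. We include the short proof.

\begin{lemma}\label{lem_density}
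For every lattice cube $Q$ of side $m\ge1$,
\begin{equation}\label{energy}
L(E\cap Q,E^c)\le Cm^{d-s}.
\end{equation}
Furthermore, $\#(E\cap Q_m(x))\ge cm^d$ for every $x\in E$ and $m\ge1$.
\end{lemma}

\begin{proof}
By \eqref{remove} and \eqref{J2}, the left-hand side of \eqref{energy} is at most
\[
L(Q,Q^c)\le C\sum_{y\in Q}\operatorname{dist}(y,Q^c)^{-s}\le Cm^{d-s}.
\]

If $A$ is finite and $y\in A$, then at least $\#A$ sites of $A^c$ lie within distance $C(\#A)^{1/d}$ of $y$. Hence $L(A,A^c)\ge c(\#A)^{1-s/d}$. Let $A_k:=E\cap Q_k(x)$ and $V_k:=\#A_k$. By \eqref{remove},
\[
cV_k^{1-s/d}\le L(A_k,A_k^c)\le2L(A_k,Q_k(x)^c)\le C\sum_{y\in A_k}(k+1-|y-x|_\infty)^{-s}.
\]
Summing over $m<k\le2m$, we get $mV_m^{1-s/d}\le Cm^{1-s}V_{2m}$. For $\theta_m:=m^{-d}V_m$ this reads $\theta_{2m}\ge c_1\theta_m^{1-s/d}$, and we may take $c_1\le1$. Since $\theta_1\ge1$, induction gives $\theta_{2^j}\ge c_1^{d/s}$ for all $j\ge0$. The claim follows because $V_m$ is nondecreasing.
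\end{proof}

Let $I(E)$ be the set of sites having a nearest neighbor of opposite spin. By \eqref{energy}, a cube of side $m$ contains at most $Cm^{d-s}$ such sites. We need to improve this exponent.

\begin{lemma}\label{lem_size}
There is $\kappa\in(0,\frac{1-s}2]$, independent of $E$, such that $\#(I(E)\cap Q)\le Cm^{d-s-2\kappa}$ for every lattice cube $Q$ of side $m\ge1$.
\end{lemma}

\begin{proof}
Let $Q$ have side $2^j$. For $0\le i\le j$, let $n_i$ be the number of its dyadic subcubes of side $2^i$ that meet $I(E)$. Fix such a subcube. By Lemma \ref{lem_density} for $E$ and $E^c$, there are at least $c2^{2id}$ pairs $(x,y)\in E\times E^c$ whose points both lie within $\ell^\infty$-distance $2^{i+1}$ of it. At most $C\eta^d2^{2id}$ of them satisfy $|x-y|<\eta2^i$. Thus, for a fixed small $\eta>0$, the pairs with $\eta2^i\le|x-y|\le C2^i$ carry an energy of at least $c2^{i(d-s)}$.

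A given pair arises in this way for a bounded number of indices $i$ and of subcubes. By \eqref{energy}, applied to a cube of side $5\cdot2^j$,
\[
\sum_{i=0}^jn_i2^{i(d-s)}\le C_12^{j(d-s)}.
\]
Fix an integer $p\ge2C_1$. If $j\ge p$, then $n_i2^{i(d-s)}\le\frac122^{j(d-s)}$ for some $i$ with $j-p\le i<j$.

Let $N_j$ be the maximum of $\#(I(E)\cap Q)$ over cubes of side $2^j$, and put $b_j:=2^{-j(d-s)}N_j$. Since $\#(I(E)\cap Q)\le n_iN_i$, we obtain
\[
b_j\le\tfrac12\max_{j-p\le i<j}b_i\qquad\text{for }j\ge p.
\]
As $b_i\le2^{is}$, this gives $b_j\le C2^{-j/p}$. We take $2\kappa:=\min\{1/p,1-s\}$.
\end{proof}

We now restate these bounds for the set $\E$. From here on we write $u:=\chi_\E$ and $\delta_hv(x):=v(x+h)-v(x)$. Every point of $\partial\E$ lies in a closed unit cube of each phase. Therefore Lemma \ref{lem_density} gives
\begin{equation}\label{density}
\min\{|B_r(x)\cap\E|,\,|B_r(x)\setminus\E|\}\ge cr^d\qquad\text{for }x\in\partial\E,\ r>0.
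\end{equation}
By Lemma \ref{lem_size}, the perimeter of $\E$ in any ball of radius $4r$, $r\ge1$, is at most $Cr^{d-s-2\kappa}$. Hence
\begin{equation}\label{transl}
\int_{B_{3r}(y)}|\delta_hu|\,dx\le C|h|\,r^{d-s-2\kappa}\qquad\text{for }y,h\in\R^d,\ r\ge1.
\end{equation}
For $|h|>r$ this follows by dividing $h$ into shorter steps, since the bound is uniform in $y$.

\section{Comparison with the fractional perimeter}\label{sec_frac}

Following \cite{CRS}, the fractional perimeter of $F\subset\R^d$ in $\Omega$ is
\[
P_s(F;\Omega):=\frac12\iint_{\R^{2d}\setminus(\Omega^c)^2}\frac{|\chi_F(x)-\chi_F(y)|}{|x-y|^{d+s}}\,dx\,dy,
\]
and $P_s(F):=P_s(F;\R^d)$. For a ground state $E$ and a ball $B$ of radius $r\ge1$,
\begin{equation}\label{Ps_bound}
P_s(\E;B)\le Cr^{d-s}.
\end{equation}
Indeed, pairs with $|x-y|\le2\sqrt d$ are controlled by \eqref{transl}. The other pairs are controlled by \eqref{J2} and by \eqref{energy} for $E$ and $E^c$.

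\begin{proposition}\label{prop_almost}
Let $E$ be a ground state and $B$ a ball of radius $r\ge1$. If $F\subset\R^d$ is measurable and $F\triangle\E\subset B$, then
\[
P_s(\E;B)\le P_s(F;B)+Cr^{d-s-\kappa}.
\]
\end{proposition}

\begin{proof}
We set $\mathcal R:=r^{d-s-\kappa}$ and $w:=\chi_F-u$. We may assume that $P_s(F;B)\le P_s(\E;B)$. Then \eqref{Ps_bound} gives
\[
\int_{\R^d}\|\delta_hw\|_{L^1}|h|^{-d-s}\,dh\le Cr^{d-s}.
\]

\textbf{Step 1.} We first smooth the perturbation. Let $\rho:=r^{\kappa/(1-s)}\in[1,r]$, let $\eta_\rho\ge0$ be a standard mollifier supported in $B_\rho$, and let $w_\rho:=w*\eta_\rho$. Since $\nabla\eta_\rho$ has zero mean,
\begin{equation}\label{grad}
\|\nabla w_\rho\|_{L^1}\le C\rho^{-d-1}\int_{B_\rho}\|\delta_hw\|_{L^1}\,dh\le C\rho^{s-1}r^{d-s}=C\mathcal R.
\end{equation}
Put $f:=u+w_\rho$ and
\[
g(x,y):=|f(x)-f(y)|-|u(x)-u(y)|,\qquad\Phi(z):=\int_{\R^d}g(x,x+z)\,dx.
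\]
Note that $\int|g(x,x+z)|\,dx\le2\|w\|_{L^1}$. We claim that, for all $z,h,h'\in\R^d$,
\begin{equation}\label{lip}
\int_{\R^d}|g(x+h,x+z+h')-g(x,x+z)|\,dx\le C(|h|+|h'|)\mathcal R.
\end{equation}
By the triangle inequality it suffices to consider $|h|,|h'|\le r$. The integrand then vanishes outside $3B\cup(3B-z)$, where $3B$ is the concentric ball of radius $3r$. It is bounded by
\[
|\delta_hf(x)|+|\delta_hu(x)|+|\delta_{h'}f(x+z)|+|\delta_{h'}u(x+z)|.
\]
So \eqref{lip} follows from \eqref{transl} and \eqref{grad}. As $g(x,x)=0$, we deduce that
\begin{equation}\label{lip2}
\int_{\R^d}|g(x,x+z)|\,dx\le C\mathcal R|z|,\qquad|\nabla\Phi|\le C\mathcal R.
\end{equation}

\textbf{Step 2.} We show that
\begin{equation}\label{Phi_lower}
\int_{\R^d}\Phi(z)|z|^{-d-s}\,dz\ge-C\mathcal R.
\end{equation}
For $\xi\in[-\frac12,\frac12)^d$ and $x\in\Z^d$ we have $u(x+\xi)=\chi_E(x)$. We apply \eqref{real} to $f(\cdot+\xi)$ and integrate in $\xi$. Denoting by $[x]$ the site whose cube contains $x$, we find
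\[
\sum_{z\in\Z^d\setminus\{0\}}\int_{\R^d}J([x],[x]+z)\,g(x,x+z)\,dx\ge0.
\]
By \eqref{J1}, \eqref{J3} and \eqref{lip2}, replacing $J([x],[x]+z)$ with $a([x],[x]+z)|z|^{-d-s}$ changes this sum by at most $C\mathcal R$.

If $p$ is bounded and $\tau\Z^d$-periodic with mean $\bar p$, and $v\in L^1(\R^d)$, then averaging $\int p(x)v(x+h)\,dx$ over $h\in[0,\tau]^d$ shows that
\[
\Big|\int_{\R^d}(p-\bar p)v\,dx\Big|\le\|p\|_{L^\infty}\sup_{h\in[0,\tau]^d}\|\delta_hv\|_{L^1}.
\]
By \eqref{lip}, we can therefore replace $a([x],[x]+z)$ with its mean $\tilde a(z)$ in $x$, with a total error of at most $C\mathcal R\sum_{z\ne0}|z|^{-d-s}$. Hence
\[
\sum_{z\ne0}\tilde a(z)\Psi(z)\ge-C\mathcal R,\qquad\text{where }\Psi(z):=\Phi(z)|z|^{-d-s}.
\]

The function $\tilde a$ is periodic, with mean $\bar a>0$. By \eqref{lip2},
\[
|\Psi(z)|\le C\mathcal R|z|^{1-d-s},\qquad|\nabla\Psi(z)|\le C\mathcal R|z|^{-d-s}.
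\]
Also, $\Psi$ is integrable at infinity because $\Phi$ is bounded. Tile $\R^d$ with half-open period cubes $T$. If $\operatorname{dist}(0,T)\ge1$, then
\[
\Big|\sum_{z\in T\cap\Z^d}\tilde a(z)\Psi(z)-\bar a\int_T\Psi\,dz\Big|\le C\mathcal R\operatorname{dist}(0,T)^{-d-s}.
\]
The finitely many remaining cubes contribute at most $C\mathcal R$ to both the sum and the integral, because $s<1$. Adding up proves \eqref{Phi_lower}.

\textbf{Step 3.} It remains to remove the mollifier. Let
\[
\Phi_0(z):=\int_{\R^d}\big(|\delta_zu+\delta_zw|-|\delta_zu|\big)\,dx,
\]
so that $\int\Phi_0(z)|z|^{-d-s}\,dz=2\big(P_s(F;B)-P_s(\E;B)\big)$. By Jensen's inequality and a change of variable,
\[
\Phi(z)\le\int\eta_\rho(h)\int\big(|\delta_zu(x+h)+\delta_zw(x)|-|\delta_zu(x+h)|\big)\,dx\,dh.
\]
The inner integrand vanishes outside $B\cup(B-z)$, and differs from that of $\Phi_0$ by at most $2|\delta_h\delta_zu(x)|$. Thus \eqref{transl} yields
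\[
\Phi(z)\le\Phi_0(z)+Cr^{d-s-2\kappa}\min\{\rho,|z|\}.
\]
Since $\int\min\{\rho,|z|\}|z|^{-d-s}\,dz=C\rho^{1-s}=Cr^\kappa$, the result follows from \eqref{Phi_lower}.
\end{proof}

An \emph{entire minimizer} is a set which minimizes $P_s(\cdot\,;B)$ with its own exterior datum, for every ball $B$. We call it trivial if it or its complement has measure zero.

\begin{lemma}\label{lem_blowdown}
Let $E$ be a nonconstant ground state and let $r_j\to\infty$. A subsequence of $\E_j:=r_j^{-1}\E$ converges in $L^1_{\rm loc}$ to an entire minimizer $\E_\infty$. Both $\E_\infty$ and its complement have measure at least $c\rho^d$ in $B_\rho$, for every $\rho>0$.
\end{lemma}

\begin{proof}
By \eqref{Ps_bound} and the compact embedding of $W^{s,1}(B_\rho)$ in $L^1(B_\rho)$, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere. The measure bounds follow from \eqref{density}.

Let $F\triangle\E_\infty\subset B_\rho$, and set $F_j:=(F\cap B_\rho)\cup(\E_j\setminus B_\rho)$. The kernel is integrable on $B_\rho\times B_\rho^c$, so $P_s(F_j;B_\rho)\to P_s(F;B_\rho)$. For large $j$, Proposition \ref{prop_almost} gives
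\[
P_s(\E_j;B_\rho)\le P_s(F_j;B_\rho)+C\rho^{d-s}(\rho r_j)^{-\kappa}.
\]
We conclude by Fatou's lemma.
\end{proof}

We close the section with the classification results that we need. Consider the statement
\begin{equation}\tag{$\mathrm B_d$}
\text{every nontrivial entire minimizer in $\R^d$ is a half-space.}
\end{equation}
By the monotonicity formula and the regularity theorem of \cite{CRS}, blow-downs of entire minimizers are minimizing cones, and it is enough to check $(\mathrm B_d)$ for cones; see also \cite{FV}. The statement holds for $d=2$ by \cite{SV}, and for $d\le7$ and $s\in(s_*,1)$ by \cite{CV}.

For $d=3$, minimizing cones are smooth away from the vertex, by \cite{SV}, dimension reduction \cite{CRS} and higher regularity \cite{BFV}. By \cite[Theorem 1.1]{Th}, for every $s\in(0,1)$, a stable $s$-minimal cone in $\R^3$ which is smooth away from the vertex is a half-space. Hence $(\mathrm B_3)$ holds for every $s\in(0,1)$.

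\section{Decay of the flatness}\label{sec_decay}

A bounded set $G\subset\R^d$ is a \emph{$\Lambda$-minimizer} if $P_s(G)\le P_s(G')+\Lambda|G\triangle G'|$ for every bounded $G'$. Its boundary $\partial G$ is the set of points all of whose neighborhoods meet both $G$ and $G^c$ in positive measure. We use the following facts from \cite[Section 3]{FFMMM}, which build on \cite{CRS,CG}. There are $c_0,\rho_0,\e_0,\alpha\in(0,1)$ and $C_0>0$, depending on $d$, $s$ and $\Lambda$, such that for every $\Lambda$-minimizer $G$ with $0\in\partial G$:
\begin{itemize}
\item[(R1)] $\min\{|B_\rho\cap G|,|B_\rho\setminus G|\}\ge c_0\rho^d$ for $\rho\le\rho_0$;
\item[(R2)] if $\partial G\cap B_1\subset\{|p\cdot\nu|<\e_0\}$ for a unit vector $\nu$, then $\partial G\cap B_{1/2}$ is a $C^{1,\alpha}$ graph with uniformly bounded norm. In particular, there is a unit vector $\nu'$ such that $|p\cdot\nu'|\le C_0|p|^{1+\alpha}$ for $p\in\partial G\cap B_{1/2}$.
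\end{itemize}

\begin{lemma}\label{lem_approx}
There is $\Lambda=\Lambda(d,s)$ with the following property. For every ground state $E$, every $x_0\in\R^d$ and every $r\ge1$, there is a $(\Lambda r^{-s})$-minimizer $G$ such that
\[
|(G\triangle\E)\cap B_{2r}(x_0)|\le Cr^{d-\kappa}.
\]
\end{lemma}

\begin{proof}
We use coordinates centered at $x_0$. Let $R\ge2r$, and let $G$ minimize
\[
P_s(G)+\Lambda r^{-s}|G\triangle(\E\cap B_R)|
\]
among subsets of $B_R$. A minimizer exists by the direct method. Intersection with a convex set does not increase $P_s$ \cite[Lemma B.1]{FFMMM}, so $G$ minimizes among all bounded sets. By the triangle inequality, it is a $(\Lambda r^{-s})$-minimizer.

Let $W:=G\triangle\E$. For $0<\rho<R$, set
\[
G_\rho:=(\E\cap B_\rho)\cup(G\setminus B_\rho),\qquad F_\rho:=(G\cap B_\rho)\cup(\E\setminus B_\rho).
\]
The minimality of $G$ and Proposition \ref{prop_almost} give
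\begin{align*}
\Lambda r^{-s}|W\cap B_\rho|&\le P_s(G_\rho;B_\rho)-P_s(G;B_\rho),\\
0&\le P_s(F_\rho;B_\rho)-P_s(\E;B_\rho)+C(1+\rho)^{d-s-\kappa}.
\end{align*}
We add these inequalities. The integrals over $B_\rho\times B_\rho$ cancel. For $x\in B_\rho$ and $y\notin B_\rho$, the four numerators add up to at most $2\chi_W(x)$. Hence, with $C_2=C_2(d,s)$,
\[
\Lambda r^{-s}|W\cap B_\rho|\le C_2\int_{W\cap B_\rho}(\rho-|x|)^{-s}\,dx+C(1+\rho)^{d-s-\kappa}.
\]
We multiply by $r^{s-1}e^{-\rho/r}$ and integrate over $\rho\in(0,R)$. For $Y:=\int_{W\cap B_R}e^{-|x|/r}\,dx$ this gives
\[
\Lambda Y\le C_2\Gamma(1-s)\,Y+Cr^{d-\kappa}+\Lambda|B_R|e^{-R/r}.
\]
We take $\Lambda:=2C_2\Gamma(1-s)$, and $R$ so large that the last term is at most $1$. Then $Y\le Cr^{d-\kappa}$, which proves the lemma.
\end{proof}

For $x\in\partial\E$ and $r>0$, we measure the flatness of the interface by
\[
\beta(x,r):=\min_{|\nu|=1}\ \sup_{y\in\partial\E\cap B_r(x)}\frac{|(y-x)\cdot\nu|}{r}\in[0,1].
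\]

\begin{proposition}\label{prop_decay}
There is $\gamma\in(0,1)$ such that every asymptotically flat ground state satisfies
\begin{equation}\label{decay}
\beta(x,r)\le Cr^{-\gamma}\qquad\text{for all }x\in\partial\E,\ r\ge1.
\end{equation}
\end{proposition}

\begin{proof}
We fix $x\in\partial\E$, write $\beta(r):=\beta(x,r)$, and put $\e_1:=\e_0/8$ and $\theta:=\kappa/(2d)$.

\textbf{Step 1.} We claim that there is $r_1\ge1$ such that, if $r\ge r_1$ and $\beta(r)\le\e_1$, then
\begin{equation}\label{onestep}
\beta(\rho)\le C_3\Big(\frac{\rho^\alpha}{r^\alpha}+\frac{r^{1-2\theta}}\rho\Big)\qquad\text{for }0<\rho\le r.
\end{equation}
Take $G$ from Lemma \ref{lem_approx} with $x_0=x$, and let $\delta:=C_4r^{1-2\theta}$. Once $C_4$ is fixed, $\delta/r$ is as small as we wish for large $r_1$.

Suppose that a point of $B_r(x)$ lies on one of $\partial G$, $\partial\E$ and has distance more than $\delta$ from the other. By (R1) or \eqref{density}, the set $G\triangle\E$ then has measure at least $c\delta^d=cC_4^dr^{d-\kappa}$ in $B_{2r}(x)$. This contradicts Lemma \ref{lem_approx} if $C_4$ is large. So, within $B_r(x)$, each boundary lies in the $\delta$-neighborhood of the other.

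Choose $y\in\partial G$ with $|y-x|\le\delta$, and let $\nu$ attain $\beta(r)$. Every $p\in\partial G\cap B_{r/2}(y)$ satisfies
\[
|(p-y)\cdot\nu|\le2(\e_1r+\delta)<\e_0r/2.
\]
Thus (R2) applies to the $\Lambda$-minimizer $\frac2r(G-y)$. It gives a unit vector $\nu'$ such that
\[
|(p-y)\cdot\nu'|\le Cr^{-\alpha}|p-y|^{1+\alpha}\qquad\text{for }p\in\partial G\cap B_{r/4}(y).
\]
Let $\delta\le\rho\le r/16$. Every $q\in\partial\E\cap B_\rho(x)$ is within distance $\delta$ of some $p\in\partial G$ with $|p-y|\le3\rho$. Therefore $|(q-x)\cdot\nu'|\le Cr^{-\alpha}\rho^{1+\alpha}+2\delta$, which is \eqref{onestep}. For the other values of $\rho$, \eqref{onestep} follows from $\beta\le1$.

\textbf{Step 2.} Let $S:=\{r>0:\beta(r)\le\e_1\}$. Fix $\eta\in(0,1)$ with $C_3\eta^\alpha\le\e_1/2$, and enlarge $r_1$ so that $C_3\eta^{-2}r_1^{-2\theta}\le\e_1/2$. By \eqref{onestep}, if $r\in S$ and $r\ge r_1$, then $[\eta^2r,\eta r]\subset S$. Iterating, we get $[r_1,\eta r]\subset S$.

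Asymptotic flatness and \eqref{density} imply that $\beta(r_j)\to0$. Hence $[r_1,\infty)\subset S$. We can now use \eqref{onestep} for every $r\ge r_1$, with $\rho=r^{1-\theta}$. This gives
\[
\beta(\rho)\le C_3(r^{-\alpha\theta}+r^{-\theta})\le2C_3\rho^{-\alpha\theta},
\]
and \eqref{decay} follows with $\gamma:=\alpha\theta$. None of the constants depends on $E$ or $x$.
\end{proof}

\section{Rigidity at the lattice scale}\label{sec_rigid}

We first show that \eqref{decay} selects a single direction.

\begin{lemma}\label{lem_direction}
If a nonconstant ground state $E$ satisfies \eqref{decay}, then there is a unit vector $\omega$ such that
\begin{equation}\label{cone}
(x-y)\cdot\omega\le C_5|x-y|^{1-\gamma}\qquad\text{for all }x\in E,\ y\in E^c.
\end{equation}
\end{lemma}

\begin{proof}
Let $b_r:=Cr^{-\gamma}$ be the bound in \eqref{decay}, and let $p\in\partial\E$. Removing from $B_r(p)$ a suitable slab of width $2rb_r$ leaves two caps, each contained in one phase. By \eqref{density}, the two phases are different once $r$ exceeds a constant. For such $r$ there is a unit vector $\nu(p,r)$ such that, for $y\in B_r(p)$,
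\begin{equation}\label{sides}
\begin{aligned}
y\in\E&\implies(y-p)\cdot\nu(p,r)\le rb_r,\\
y\notin\E&\implies(y-p)\cdot\nu(p,r)\ge-rb_r.
\end{aligned}
\end{equation}

Let $p,p'\in\partial\E$ with $|p-p'|\le r$, and put $\nu:=\nu(p,r)$ and $\nu':=\nu(p',2r)$. We claim that $|\nu-\nu'|\le16b_r$. Otherwise, the point $y:=p+\frac r2\frac{\nu-\nu'}{|\nu-\nu'|}$ satisfies
\[
(y-p)\cdot\nu=-(y-p)\cdot\nu'=\tfrac r4|\nu-\nu'|>4rb_r.
\]
Since $|(p-p')\cdot\nu'|\le2rb_{2r}\le2rb_r$, we see from \eqref{sides} that both $y\notin\E$ and $y\in\E$, which is absurd.

It follows that $\nu(p,2^j)$ converges to a vector $\omega$ independent of $p$, and that $|\nu(p,2^j)-\omega|\le C2^{-j\gamma}$. So \eqref{sides} holds for large dyadic $r$ with $\omega$ in place of $\nu(p,r)$, after enlarging the constant in $b_r$. Given $x\in E$ and $y\in E^c$, choose $p\in\partial\E$ on the segment joining them, and a dyadic $r>|x-y|$ which is large enough and comparable to $|x-y|$. Adding the inequalities for $x$ and $y$ gives \eqref{cone}.
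\end{proof}

Next, we compare a ground state with a translate. For $z\in\tau\Z^d$, the set $E':=E-z$ is also a ground state. Let
\[
D^+:=E\setminus E',\qquad D^-:=E'\setminus E.
\]
For a finite $A\subset D^-$, we apply \eqref{remove} to $E^c$ and to $E'$, and get
\[
L(A,E)\le L(A,E^c\setminus A),\qquad L(A,(E')^c)\le L(A,E'\setminus A).
\]
When we add these inequalities, the interactions of $A$ with $E\cap E'$ and with $(E\cup E')^c$ cancel. What remains is
\begin{equation}\label{swap}
L(A,D^+)\le L(A,D^-\setminus A)\qquad\text{for every finite }A\subset D^-.
\end{equation}

\begin{lemma}\label{lem_birkhoff}
A ground state which satisfies \eqref{cone} also satisfies \eqref{birkhoff}.
\end{lemma}

\begin{proof}
Let $z\in\tau\Z^d$ with $z\cdot\omega>0$. We must show that $D^-$ is empty. Fix an integer $m\ge2$ with $m\,z\cdot\omega>C_5|mz|^{1-\gamma}$. If $x\in D^-$, then $x\notin E$ and $x+z\in E$, while $x+mz\notin E$ by \eqref{cone}. So $x+kz\in D^+$ for some $1\le k<m$. Hence there is $c_z>0$ such that $L(\{x\},D^+)\ge c_z$ for all $x\in D^-$.

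For $\e>0$ let $\phi(x):=e^{-\e|x|}$. We apply \eqref{swap} to the finite sets $A=D^-\cap\{\phi>t\}$ and integrate over $t>0$:
\[
c_z\sum_{x\in D^-}\phi(x)\le\sum_{x,y\in D^-}J(x,y)\big(\phi(x)-\phi(y)\big)_+\le\mu(\e)\sum_{x\in D^-}\phi(x),
\]
where
\[
\mu(\e):=\sup_x\sum_yJ(x,y)\min\{1,\e|x-y|\}.
\]
The sum of $\phi$ over $D^-$ is finite, and $\mu(\e)\to0$ as $\e\to0$. Therefore $D^-=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flat}]
Property \eqref{birkhoff} follows from Proposition \ref{prop_decay} and Lemmas \ref{lem_direction} and \ref{lem_birkhoff}. It says that
\begin{equation}\label{coset}
(x-y)\cdot\omega\le0\qquad\text{if }x\in E,\ y\in E^c\text{ and }x-y\in\tau\Z^d.
\end{equation}
We claim that $(x-y)\cdot\omega\le M$ for all $x\in E$ and $y\in E^c$. This gives \eqref{planelike} with $t:=\inf_{y\in E^c}y\cdot\omega$.

If $\tau=1$, the claim with $M=0$ is \eqref{coset}. In general, fix $T$ so large that $T-\sqrt d\,\tau>C_5(T+\sqrt d\,\tau)^{1-\gamma}$. Choose $y'\in y+\tau\Z^d$ within distance $\sqrt d\,\tau$ of $x-T\omega$. Then $y'\in E$ by \eqref{cone}, and so $(y'-y)\cdot\omega\le0$ by \eqref{coset}. The claim follows with $M:=T+\sqrt d\,\tau$.
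\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dim}]
In cases (i) and (ii), statement $(\mathrm B_d)$ holds, and $E$ is asymptotically flat by Lemma \ref{lem_blowdown}.

In case (iii) we may assume $d\ge4$, and $(\mathrm B_{d-1})$ holds. Let $\mathcal C$ be a blow-down of the set $\E_\infty$ in Lemma \ref{lem_blowdown}. It is a nontrivial minimizing cone and, by a diagonal argument, a blow-down of $\E$. It suffices to show that $\mathcal C$ is a half-space.

We have $\mathcal C-tz\subset\mathcal C$ for $t>0$. The monotone limits $\mathcal C^\pm:=\lim_{t\to\infty}(\mathcal C\pm tz)$ are entire minimizers, invariant in the direction $z$, and $\mathcal C^-\subset\mathcal C\subset\mathcal C^+$.

If both limits are trivial, then $\mathcal C$ is the subgraph of a real function on $z^\perp$. Such a minimizer is a half-space when $(\mathrm B_{d-1})$ holds, by \cite[Theorem 1.2]{FV}.

Otherwise, one limit is a cylinder over a nontrivial entire minimizer in $\R^{d-1}$ \cite[Theorem 10.1]{CRS}, and hence is a half-space. The cone $\mathcal C$ then contains, or is contained in, a half-space through the origin. A minimizer is of class $C^{1,\alpha}$ near a boundary point at which it has a tangent ball \cite[Corollary 6.2]{CRS}. So $\mathcal C$ is a half-space in this case too.
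\end{proof}

\section{Classification for translation invariant couplings}\label{sec_class}

In this section $\tau=1$, so that $J(x,y)$ is an even function of $x-y$. If $\Sigma$ is a coset of a subgroup of $\Z^d$, a \emph{ground state in $\Sigma$} is defined as before, with all sums restricted to $\Sigma$. The next lemma rests on the calibration of \cite{Ca,Pa}, whose lattice form appears in \cite{DSaV}.

\begin{lemma}\label{lem_layer}
Let $\ell$ be affine, and suppose that $\Sigma\cap\{\ell<0\}\subset E\subset\Sigma\cap\{\ell\le0\}$. Put $\Sigma_0:=\Sigma\cap\{\ell=0\}$. Then $E$ is a ground state in $\Sigma$ if and only if $\Sigma_0$ is empty or $E\cap\Sigma_0$ is a ground state in $\Sigma_0$.
\end{lemma}

\begin{proof}
Let $\zeta(x,y):=\operatorname{sgn}(\ell(y)-\ell(x))$, and for $F\subset\Sigma$ define
\[
e_F(x,y):=|\chi_F(x)-\chi_F(y)|-\zeta(x,y)\big(\chi_F(x)-\chi_F(y)\big)\ge0.
\]
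The reflection $y\mapsto2x-y$ shows that $\sum_{y\in\Sigma}J(x,y)\zeta(x,y)=0$ for $x\in\Sigma$. Hence, for any two subsets $E,F$ of $\Sigma$ with finite symmetric difference,
\begin{equation}\label{calib}
\mathcal H(\chi_F\,|\,E)=\sum_{x,y\in\Sigma}J(x,y)\big(e_F(x,y)-e_E(x,y)\big).
\end{equation}
For our set $E$, the function $e_E$ vanishes outside $\Sigma_0\times\Sigma_0$, while $\zeta$ vanishes on $\Sigma_0\times\Sigma_0$. So \eqref{calib} is at least the relative energy of $F\cap\Sigma_0$ with respect to $E\cap\Sigma_0$, computed in $\Sigma_0$. Equality holds if $F\triangle E\subset\Sigma_0$. This proves both implications.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}]
By repeated use of Lemma \ref{lem_layer}, every lexicographic half-space is a ground state.

Conversely, we show that every nonconstant ground state $E$ in a coset $\Sigma\subset\Z^d$ satisfies the hypothesis of Lemma \ref{lem_layer}, for some $\ell$ which is nonconstant on $\Sigma$. We need this only when $\Sigma=\Z^d$ or $\Sigma$ has rank less than $d$. The theorem then follows by induction on the rank, since constant states correspond to $\ell=\pm1$.

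For $\Sigma=\Z^d$, the claim is Corollary \ref{cor_dim}(i) with $M=0$. If $d=3$ and $\Sigma$ has rank two, then in lattice coordinates on $\Sigma$ the coupling is comparable to $|x-y|^{-3-s}$, and the claim is Lemma \ref{lem_plane} below.

If $\Sigma$ has rank one, the restricted coupling has finite first moment. By \eqref{remove}, $L(E\cap Q,\Sigma\setminus E)$ is then bounded uniformly over intervals $Q$. So $E$ has finitely many sign changes. If $z$ generates $\Sigma-\Sigma$, the sets $D^\pm$ are finite, and \eqref{swap} with $A=D^-$ gives $L(D^-,D^+)=0$. Hence one of $D^\pm$ is empty, and $E$ is a half-line.
\end{proof}

\appendix
\section{Ground states in a lattice plane}

The model induced on a lattice plane of $\Z^3$ has finite first moment, and behaves at large scales like an anisotropic length. The lemma that we need is a long-range version of the results of Morse and Hedlund \cite{Mo,He}.

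\begin{lemma}\label{lem_plane}
Let $J$ be a symmetric, translation invariant coupling on $\Z^2$ which is comparable to $|x-y|^{-3-s}$. Then every nonconstant ground state $E$ satisfies \eqref{planelike} with $M=0$, for some $\omega$ and $t$.
\end{lemma}

\begin{proof}
The proof of Lemma \ref{lem_density} now gives $L(E\cap Q,E^c)\le Cm$. Using the isoperimetric inequality $L(A,A^c)\ge c(\#A)^{1/2}$, it also gives $mV_m^{1/2}\le CV_{2m}$. Hence \eqref{density} holds, and $\E$ has perimeter at most $Cr$ in every disk of radius $r$. The proofs of Lemmas \ref{lem_direction} and \ref{lem_birkhoff} use only \eqref{density} and the periodicity, positivity and summability of $J$. So it suffices to prove \eqref{decay}. We write $J(z):=J(0,z)$.

\textbf{Step 1.} We show that $\beta(x,r)\to0$ as $r\to\infty$, uniformly in $x\in\partial\E$. Take $x_j\in\partial\E$ and $r_j\to\infty$. Along a subsequence, $u_j:=u(x_j+r_j\,\cdot)$ converges in $L^1_{\rm loc}$ to $\chi_F$, where $F$ is a nontrivial set of locally finite perimeter.

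Let $v-\chi_F$ be a bounded $BV$ function with compact support, and let $0\le\phi\le1$ be a smooth cutoff equal to $1$ near this support. We test \eqref{real} with $(1-\phi)u_j+\phi v$, after rescaling and averaging over $\xi$ as in Proposition \ref{prop_almost}. Writing $h:=z/r_j$, we obtain
\[
\sum_zJ(z)\,r_j\!\int\phi|\delta_hu_j|\le\sum_zJ(z)\,r_j\!\int\Big(\phi|\delta_hv|+|\delta_h\phi|\,|v-u_j|(\cdot+h)\Big).
\]
Each summand is at most $C_{\phi,v}J(z)|z|$, which is summable. The terms containing $\delta_h\phi$ tend to zero, because $v=\chi_F$ on the support of $\nabla\phi$. By lower semicontinuity on the left and dominated convergence on the right,
\[
\int\phi\,\sigma(D\chi_F)\le\int\phi\,\sigma(Dv),\qquad\text{where }\sigma(p):=\sum_zJ(z)|z\cdot p|.
\]
So $F$ minimizes the anisotropic perimeter defined by $\sigma$ in every disk.

The norm $\sigma$ is strictly convex: for linearly independent $p,q$ there is $z\in\Z^2$ with $z\cdot p>0>z\cdot q$. Hence segments are the only shortest curves, and $\partial F$ consists of disjoint straight lines. Two adjacent lines could be reconnected to save length. So $F$ is a half-plane, and the claim follows from \eqref{density}.

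\textbf{Step 2.} For a unit vector $\nu$, call $(x,y)\in E\times E^c$ \emph{inverted} if $(x-y)\cdot\nu>0$. Let $X_\nu(\Omega)$ be the sum of $J(x,y)$ over inverted pairs in $\Omega\times\Omega$. If $H$ is an open half-plane with outer normal $\nu$ and $\Omega\subset\Z^2$ is finite, then
\begin{equation}\label{cacc}
X_\nu(\Omega)\le L\big((E\triangle H)\cap\Omega,\Omega^c\big).
\end{equation}
To see this, use \eqref{calib} with $\ell(x)=x\cdot\nu$ and $F=(H\cap\Omega)\cup(E\setminus\Omega)$. On $\Omega\times\Omega$ we have $e_F=0$, and $e_E=2$ on inverted pairs. For $x\in\Omega$ and $y\notin\Omega$, we have $|e_F-e_E|\le2\chi_{E\triangle H}(x)$.

\textbf{Step 3.} After a translation, let $0\in I(E)$, and write $Q_k:=Q_k(0)$. Let $\e>0$ be small and $r$ a large integer. By Step 1 and \eqref{density}, in $Q_{40r}$ the set $E$ agrees with a half-plane $H_0=\{x\cdot\nu_0<0\}$ outside the strip $\{|x\cdot\nu_0|\le\e r\}$. After relabeling the axes, $\nu_0\cdot e_2\ge1/\sqrt2$. Averaging \eqref{cacc} over $\Omega=Q_k$ with $20r\le k\le40r$ gives
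\[
X_{\nu_0}(Q_{20r})\le Cr^{-1}\#\big((E\triangle H_0)\cap Q_{40r}\big)\le C\e r.
\]
Consider the columns $\{k\}\times[-10r,10r]$ with $|k|\le3r$. All but $C\e r$ of them contain no inverted vertical bond, and therefore have exactly one sign change.

Let $p(k)$ be the number of horizontal bonds with opposite spins between the columns $k$ and $k+1$, and set $p(k):=0$ for $|k|>3r$. Then $\sum_kp(k)\le Cr$. Fix $\e$ small. By the maximal inequality, there are columns $k_-\in[-3r,-2r]$ and $k_+\in[2r,3r]$, each with one sign change, such that
\[
\sum_{|k-k_\pm|\le m}p(k)\le Cm\qquad\text{for all }m\ge1.
\]
Let $H$ be the half-plane below the line through the midpoints of these two sign changes, and let $\nu$ be its outer normal. Let $\Omega$ be the lattice rectangle $[k_-,k_+]\times[-10r,10r]$. In $\Omega$, the set $E\triangle H$ lies in $\{|x_2|\le5r\}$, and has at most $Cm$ sites in a column at distance $m$ from the nearer vertical side. By \eqref{cacc},
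\begin{equation}\label{excess}
X_\nu(Q_{2r})\le X_\nu(\Omega)\le C\sum_{m=1}^{3r}m\cdot m^{-1-s}\le Cr^{1-s}.
\end{equation}

\textbf{Step 4.} Let $x\in E\cap Q_r$ and $y\in Q_r\setminus E$ satisfy $(x-y)\cdot\nu=\delta r\ge100$. Then $\delta\le3$. Put $m:=\lfloor\delta r/10\rfloor$. The sets $E\cap Q_m(x)$ and $Q_m(y)\setminus E$ each have at least $cm^2$ sites. Hence there is $h\in Q_{2m}(x-y)$ such that $q\notin E$ and $q+h\in E$ for at least $cm^2$ sites $q\in Q_m(y)$. Note that $h\cdot\nu\ge\delta r/2$.

For $0\le i\le m$, let $h_i$ be a lattice point nearest to $ih/m$. Then
\[
(h_i-h_{i-1})\cdot\nu\ge5-\sqrt2>0,\qquad|h_i-h_{i-1}|\le C/\delta.
\]
For each of our sites $q$, one of the pairs $(q+h_i,q+h_{i-1})$ is inverted, and it lies in $Q_{2r}$. Some index $i$ occurs for at least $cm$ sites $q$. Thus $X_\nu(Q_{2r})\ge c\,\delta^{4+s}r$, and \eqref{excess} gives $\delta\le Cr^{-s/(4+s)}$.

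Every point of $\partial\E$ is within distance $1$ of a site of $E$ and of a site of $E^c$. Therefore \eqref{decay} holds with $\gamma=s/(4+s)$.
\end{proof}

\end{document}
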